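\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mld}{\mathrm{mld}}
\newcommand{\hmi}{\mathrm{hmi}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\lSFT}{\mathrm{lSFT}}
\newcommand{\Hol}{\mathrm{Hol}}

\title{Graded links of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A small sphere around an isolated singular point of a complex variety $X$ cuts out a contact manifold $(L,\xi)$, called the link. Birational geometry sorts singularities by an invariant of a different kind, the minimal log discrepancy $\mld(X) \in \Q_{\geq 0} \cup \{-\infty\}$. It is defined whenever $X$ is normal and $c_1(\xi)$ is torsion. The singularity is canonical if $\mld(X) \geq 1$, log terminal if $\mld(X)>0$, and log canonical if $\mld(X) \geq 0$. The smooth manifold $L$ does not determine these properties: $S^5$ is the link of a smooth point, and also of hypersurface singularities which are not log canonical \cite{brieskorn}.

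McLean \cite{mclean} discovered that the contact structure retains more. For $H^1(L;\Q) = 0$ he defined an invariant $\hmi(L,\xi)$ from the indices of Reeb orbits. He proved that it equals $2\,\mld(X)-2$ for canonical singularities, and that it is negative for all others. His theorem does not distinguish between any two non-canonical singularities. In particular it leaves open whether log canonicity is a property of the contact link. In this paper we show that it is, and that $\mld(X)$ is a contact invariant throughout its range.

Our index computations use gradings like those of Kontsevich and Seidel \cite{seidel}. A complex volume form turns relative Maslov indices into absolute ones. A circle action then shifts the grading by an amount which can be read off from its effect on that form. Seidel computed this shift for weighted homogeneous polynomials \cite[Section 4]{seidel}, and his answer is $-2$ times the log discrepancy of the weights. A general singularity has no circle action. However, a resolution has many local ones, which rotate holomorphic arcs through the singular point, and their shifts are again log discrepancies. Since the grading lives on the link, shifts coming from two singularities with the same link can be compared. We prove three results.

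{\bf (a) Log canonical singularities.} Two normal isolated singularities whose links are contactomorphic, with torsion first Chern class, have the same minimal log discrepancy (Theorem \ref{th:invariance}). If one of them is log canonical, so is the other. There is no assumption on $H^1(L)$.

{\bf (b) Reeb orbits.} McLean's formula $\hmi(L,\xi) = 2\,\mld(X)-2$ holds for non-canonical singularities as well (Theorem \ref{th:reeb}). We prove the inequality $\leq$; the opposite one is due to him. Thus, when $H^1(L;\Q) = 0$, a singularity is log canonical iff its link has a contact form whose Reeb orbits have indices bounded below.

{\bf (c) Ages.} For each free homotopy class of loops in $L$, take the infimum of the log discrepancies of the arcs in that class. We call this the age, after the invariant of quotient singularities \cite{ito-reid}. The whole age function is a contact invariant (Theorem \ref{th:invariance}).

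Log terminality by itself can already be detected by applying \cite{mclean} to the index one cover, but this gives neither the value of $\mld(X)$ nor the log canonical case. Before McLean, Kwon and van Koert \cite{kwon-vankoert} had shown that the links of Brieskorn singularities tell which of them are canonical. Li and Zhou \cite{li-zhou} express the minimal log discrepancy of a Fano cone through the Reeb orbits of its conic contact forms. For hypersurfaces, the \emph{embedded} contact type of the link determines the log canonical threshold \cite{mclean-lct}. De Fernex and Tu \cite{defernex-tu} use McLean's theorem at the other end of the scale, to recognize smooth points.

The proof follows a holomorphic disc through the singular point while the complex structure near that point is changed into a second one. In a limit of this sort, the disc may come to pass through the singular point several times. Each additional passage of log discrepancy $a$ changes the expected complex dimension by $1-a$. For canonical singularities this does no harm, but for $a<1$ it ruins the dimension count. We deal with this in two steps. First, the discs which are \emph{limits} of discs missing the singular point always have positive codimension, whatever their expected dimension is (Proposition \ref{th:frontier}). Second, we let the almost complex structure depend on the point of the disc, in such a way that only one passage sees the new complex structure (Lemma \ref{th:horn}). No virtual fundamental classes are needed.

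The first step uses a finite-dimensional model for the space of discs, in the spirit of the theorem of Grinberg--Kazhdan and Drinfeld on formal arcs \cite{grinberg-kazhdan,drinfeld}; for holomorphic arcs see \cite{kollar-nemethi}. The interpretation of log discrepancies as codimensions is familiar from \cite{emy}. A connection between arc spaces and pseudo-holomorphic curves was suggested in \cite{mclean}.

{\em Notation and conventions.} A singularity means a normal affine variety of dimension $n \geq 2$ together with an isolated singular point (or a smooth point), whose link has torsion first Chern class. The last condition says that $X$ is numerically $\Q$-Gorenstein \cite[Section 3]{mclean}. Discrepancies are taken in the numerical sense, which for $\Q$-Gorenstein $X$ is the usual one. We write $D_r = \{|z| \leq r\} \subset \C$, $D = D_1$, $A = \{1/2 \leq |z| \leq 1\}$, and $d^cf = -df \circ J$. Spaces of maps from compact domains carry the $W^{2,2}$-topology, and Hilbert manifolds are separable. Generic means belonging to a suitable residual set.

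\section{Basic notions}

\subsection{Links and ends}

Let $X \subset \C^N$ be a singularity, with singular point $x = 0$. Set $U_r = \{p \in X : |p| \leq r\}$, $U = U_1$ and $W = U \setminus \{x\}$. After rescaling we may assume that $W$ is smooth and that $|p|^2$ has no critical points on it. Then $L = \partial U$. Let $I$ be the complex structure of $W$, and set $\lambda = d^c(|p|^2/4)$, $\omega = d\lambda$. The Liouville flow increases $\log |p|^2$ at a rate which lies in $(0,1]$. Hence it is complete in negative time, and identifies $(W,\lambda)$ with the negative half of the symplectization of $(L,\xi)$.

An {\em end} is a pair $(J',\psi)$ consisting of an $\omega$-compatible almost complex structure and a function, both defined on a punctured neighbourhood of $x$, which arises in one of two ways.
\begin{itemize}
\item[(i)] {\em Algebraic ends.} Take a second singularity $X'$ and a contactomorphism of the links which preserves coorientations. It lifts to the symplectizations, and so identifies punctured neighbourhoods of the two singular points, preserving $\lambda$. Let $J'$ be the complex structure of $X'$, and $\psi = \log(|p'|^2/4)$. In particular $X$ itself defines an end, with $J' = I$.
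\item[(ii)] {\em Contact ends.} Take a nondegenerate contact form $\alpha$ for the cooriented structure $\xi$, and write the symplectization as $(\R \times L,e^\psi\alpha)$. Let $J'$ be $\R$-invariant, preserve $\xi$, and map $\partial_\psi$ to the Reeb field.
\end{itemize}
We set $\psi(x) = -\infty$. In both cases $\lambda = e^\psi d^c\psi$, and $\psi$ is subharmonic along $J'$-holomorphic curves. Moreover, there is an $\hbar>0$ with the following property. If a compact connected $J'$-holomorphic curve $C$ has nonempty boundary contained in the levels $\psi = c$ and $\psi = c-2$, and meets the level $\psi = c-1$, then
\begin{equation} \label{eq:monotone}
\textstyle\int_C \omega \geq \hbar\, e^c.
\end{equation}
For algebraic ends this is Lelong's inequality in the ambient affine space. For contact ends it follows from the monotonicity lemma and translation invariance.

\subsection{Gradings and arcs\label{subsec:gradings}}

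A {\em grading} is a nowhere vanishing section $\theta$ of $(\Lambda^n_\C T^*W)^{\otimes m}$, for some $m \geq 1$. For $m = 2$ this is the datum which defines an $\infty$-fold Maslov covering in \cite[Section 2]{seidel}. Gradings exist because $c_1(\xi)$ is torsion, and we fix one. If $e$ is a loop of complex frames in $TW$, let $\mu(e) \in \Q$ be $1/m$ times the winding number of $\theta(e)$. The space of compatible complex structures on a symplectic vector space is contractible. Therefore $\mu$ makes sense for all such structures at once, and $\theta$ also serves as a grading for any end. For a contact end it determines Conley--Zehnder indices $\CZ(y) \in \Q$ of the closed Reeb orbits.

By Hironaka's theorem there are functions $f_0,\dots,f_s$, vanishing simultaneously only at $x$, whose blowup $Y \subset U \times \C\mathrm{P}^s$ is smooth and has a simple normal crossing exceptional divisor $E = \bigcup_j E_j$. Let $b_j > 0$ be the order of the ideal $(f_0,\dots,f_s)$ along $E_j$. A holomorphic disc in $U$ which is not identically $x$ has a unique lift to $Y$. We use the same letter for both.

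\begin{lemma} \label{th:discrepancy}
There are $k_j \in \Q$ with the following property. If $u: \Delta \rightarrow Y$ is a continuous disc whose boundary avoids $E$, and $e$ is a complex frame of $u^*TY$, then $\mu(e|\partial\Delta)$ equals
\[
\kappa(u) = \textstyle\sum_j k_j\, (u \cdot E_j).
\]
The $k_j$ are the discrepancies of the $E_j$. In particular they do not depend on $\theta$.
\end{lemma}

\proof $\theta$ trivializes $K_Y^{\otimes m}$ away from $E$. This defines a relative Chern class in $H^2(Y,Y \setminus E) \cong H_{2n-2}(E)$, which we write as $m\sum_j k_j[E_j]$. Evaluating it on $u$ gives the formula. Its image in $H^2(Y)$ is $mc_1(K_Y)$, so $K_Y - \sum_j k_jE_j$ has degree zero on all curves in $E$. By the negativity lemma \cite[Lemma 3.39]{kollar-mori}, this characterizes the discrepancies. \qed

An {\em arc} is a nonconstant holomorphic germ $\gamma: (\C,0) \rightarrow (X,x)$. Its restriction to a small circle defines a free homotopy class $[\gamma]$ of loops in $W \simeq L$. Its {\em contact vector} $d = (d_j)$ records the intersection multiplicities with the $E_j$. The {\em order} and the {\em log discrepancy} of $\gamma$ are
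\[
b(\gamma) = b(d) = \textstyle\sum_j b_jd_j, \qquad a(\gamma) = a(d) = \textstyle\sum_j (k_j+1)d_j.
\]
Thus $b(\gamma)$ is the least vanishing order of the $f_i \circ \gamma$. By definition, $\mld(X)$ is $\min_j (k_j+1)$ if that number is nonnegative, and $-\infty$ otherwise. Equivalently,
\begin{equation} \label{eq:mld}
\mld(X) = \inf_g\, \age_X(g), \qquad \text{where } \age_X(g) = \inf\{a(\gamma) : [\gamma] = g\}.
\end{equation}
The age is $+\infty$ if $g$ contains no arcs. Its independence of $Y$ will be a special case of Theorem \ref{th:invariance}.

Given an arc, take coordinates $y_1,\dots,y_n$ on $Y$, centred at $\gamma(0)$, in which the components of $E$ through that point are coordinate hyperplanes. Number the $d_j$ accordingly, with $d_j = 0$ for the remaining coordinates. After rescaling, the chart $V = \{|y_j|<2\}$ lies over $U_{1/2}$ and meets no other components of $E$. We may also assume that $f_0$ generates the ideal $(f_0,\dots,f_s)$ on $V$. The {\em model arc}
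\[
D \longrightarrow V, \qquad z \longmapsto (z^{d_1},\dots,z^{d_n})
\]
has the same contact vector and homotopy class as the given one. Its boundary is an orbit of the circle action on $V$ with weights $d_j$. This action carries the coordinate frame into the loop of frames $e_d = (z^{d_j}\partial/\partial y_j)_j$, $|z| = 1$. By Lemma \ref{th:discrepancy} the resulting shift is
\begin{equation} \label{eq:shift}
\mu(e_d) = \textstyle\sum_j d_j + \sum_j k_jd_j = a(d).
\end{equation}

\subsection{Discs near a model arc\label{subsec:discs}}

Fix a model arc $\gamma$ with contact vector $d$, and write $a = a(d)$, $b = b(d)$. Let $H$ be the Hilbert space of holomorphic maps $D \rightarrow \C^n$. If $u$ maps the annulus $A$ holomorphically into $V$, set
\[
q(u) = \big(z^{-d_j}\,y_j(u(z)) - 1\big)_j : A \longrightarrow \C^n.
\]
Let $\Psi(u) \in H$ be the part of the Laurent series of $q(u)$ of degree $\geq 0$. We say that $u$ is {\em near $\gamma$} if $|q(u)|<\epsilon_0$ on $A$, where $\epsilon_0<1/2$ is a constant fixed by the next Lemma. For $h \in H$ with $\sup|h| < \epsilon_0$, let $\gamma_h: D \rightarrow V$ be the disc with $q(\gamma_h) = h$.

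\begin{lemma} \label{th:unique}
If $\epsilon_0$ is small, any holomorphic $u: D \rightarrow U$ near $\gamma$ with $u(0) = x$ has order at most $b$ at the origin. If the order is $b$, then $u = \gamma_{\Psi(u)}$.
\end{lemma}

\proof By Rouch{\'e}'s theorem $f_0 \circ u$ has exactly $b$ zeros, which proves the first claim. If the order is $b$, all these zeros are at the origin and the $(f_i/f_0) \circ u$ are holomorphic on $D$. Apply the maximum principle to these functions and to the coordinates of $\C^N$. It shows that $u$ is uniformly close to $\gamma$ as a map to $Y$, hence lies in $V$. Then $y_j \circ u$ has $d_j$ zeros, all at the origin. So $q(u)$ extends holomorphically over $D$, and equals $\Psi(u)$. \qed

We will use smooth families $J = (J_z)_{z \in D}$ of $\omega$-compatible almost complex structures on $W$. We say that $J$ is {\em supported} in a subset of $D \times U$ if it equals $I$ elsewhere. All our families will be supported in $D_{1/4} \times U_{1/2}$. We call $J$ {\em admissible} if it equals $I$ near $D \times \{x\}$; for a path of admissible families, the neighbourhood must be independent of the parameter. An admissible family extends to $Y$. Let $\MM(J)$ be the space of maps $u: D \rightarrow Y$ near $\gamma$ which satisfy $du \circ i = J_z \circ du$. By the maximum principle they all lie over $U_{1/2}$.

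\begin{lemma} \label{th:fredholm}
$\MM(J)$ is a Hilbert manifold, and $\Psi: \MM(J) \rightarrow H$ is a smooth Fredholm map of real index $2(a-\kappa(u))$. At finitely many interior points $z$ such that $J = I$ near $(z,u(z))$, one can prescribe arbitrary finite holomorphic jets of a tangent vector to $\MM(J)$.
\end{lemma}

\proof In the frame $e_d$, the linearized Cauchy--Riemann operator $D_u$ is the standard $\bar\partial$ on $A$. Use this frame to extend $u^*TY$ and $D_u$ over the Riemann sphere. By Lemma \ref{th:discrepancy} and \eqref{eq:shift}, the extended bundle has degree $a-\kappa(u)$. The linearization of $\Psi$ vanishes on exactly those boundary values which extend holomorphically to $|z| \geq 1$ with a zero at $\infty$. Hence $(D_u,d\Psi)$ is Fredholm, and its index is that of the extended operator on sections which vanish at $\infty$. By Riemann--Roch \cite[Appendix C]{mcduff-salamon} this is $2(a-\kappa(u))$.

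In particular $D_u$ has closed image. An element of its cokernel solves the adjoint equation with zero boundary values. It vanishes on $A$, and then everywhere by unique continuation. So $D_u$ is onto. Near points where $J = I$ one can twist $u^*TY$ by a negative divisor, and the same argument applies to the twisted operator. This allows one to correct a cut off local solution without changing its jets. \qed

Let $\NN(J) \subset \MM(J)$ consist of those discs which meet $E$ only at $z = 0$, with contact vector $d$. This is a submanifold of real codimension $2\sum_j d_j$. Therefore {\em $\Psi|\NN(J)$ has index zero}. For a path of families, the same statements hold with all indices raised by one.

We also need a variant which involves an end $(J',\psi)$. Suppose only that $J = I$ near each point of $(D \setminus \{0\}) \times \{x\}$. A {\em $J$-disc with end $J'$} is a continuous map $u: D \rightarrow U$ near $\gamma$ with these properties:
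\begin{itemize}
\item[(i)] $u(0) = x$, and $u$ is $J$-holomorphic on $D \setminus \{0\}$;
\item[(ii)] over some punctured disc $D_\rho \setminus \{0\}$ it avoids $x$, and $J = J'$ near its graph;
\item[(iii)] for a contact end, the puncture has finite Hofer energy.
\end{itemize}
For an algebraic end, the germ of $u$ at $0$ is an arc on $X'$, and we let $a_0(u)$ be its log discrepancy. For a contact end, $u$ converges exponentially to a closed Reeb orbit $y$ \cite{hwz,wendl}, and we set $a_0(u) = (\CZ(y)+n-1)/2$. Let $\kappa^*(u)$ be the contribution to $\kappa$ of the intersections with $E$ at points $z \neq 0$.

\begin{lemma} \label{th:end-index}
The $J$-discs with end $J'$ are contained in countably many Hilbert manifolds of maps, on which $\Psi$ is Fredholm of index $2(a-a_0(u)-\kappa^*(u))$. Outside $D_\rho$, jets can be prescribed as in Lemma \ref{th:fredholm}.
\end{lemma}

\proof Take $\rho$ rational. Consider maps which are $J$-holomorphic into $Y$ for $|z| \geq \rho/2$ and $J'$-holomorphic for $|z| \leq \rho$, and whose graph over the overlap lies in the interior of the set $\{J = J'\}$. For an algebraic end, regard the inner part as a map to a resolution of $X'$. Both resolutions use the same grading. So the proof of Lemma \ref{th:fredholm} applies, with the discrepancies of $X'$ entering into $\kappa$ over $D_\rho$. Fixing the contact vector at $0$ then gives the stated index.

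For a contact end, regard the inner part as a punctured disc asymptotic to $y$, with the usual exponential weights \cite{wendl}. The extended operator now lives on a sphere with one negative puncture. Including the two asymptotic parameters, its index is $n+1+2(a-\kappa^*(u))-\CZ(y)$. The zero at $\infty$ subtracts $2n$. Surjectivity is proved as before. \qed

\section{Limits of discs}

\subsection{The codimension of a limit}

For a closed disc $\Delta \subset \C$, let $\HH(\Delta)$ be the Hilbert manifold of holomorphic maps from $\Delta$ to the interior of $Y$ whose boundary avoids $E$. A {\em jet submanifold} is a connected complex submanifold $Q \subset \HH(\Delta)$ with the following property: each tangent space contains all sections which vanish to sufficiently high order on some finite set of interior points. Its {\em weight} is
\[
w(Q) = \mathrm{codim}_\C\, Q + \kappa(u), \qquad u \in Q.
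\]
In this subsection $d$ is a contact vector or zero. Let $S_d \subset \HH(\Delta)$ consist of the discs which meet $E$ at most at the centre, with multiplicities $d$. Its components are jet submanifolds of weight $a(d)$. In particular, $S_0$ is the set of discs which miss $x$.

A sequence of discs may converge in $X$ although the lifts to $Y$ do not converge. This is controlled by the degree $\beta(u) = \sum_j b_j(u \cdot E_j)$ of the common zero divisor of the $f_i \circ u$.

\begin{lemma} \label{th:lifts}
Suppose that $u_k,u \in \HH(\Delta)$, that $u_k \rightarrow u$ uniformly as maps to $X$, and that $\beta(u_k) = \beta(u)$. Then $u_k \rightarrow u$ uniformly as maps to $Y$.
\end{lemma}

\proof Let $P_k$ and $P$ be the monic polynomials which define the common zero divisors. Any limit point of the $P_k$ divides $P$ and has the same degree. Hence $P_k \rightarrow P$. The vector-valued functions $(f_i \circ u_k/P_k)_i$ therefore converge to one without zeros. \qed

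Let $\partial S_d$ be the set of those $u \in \HH(\Delta) \setminus S_d$ which are holomorphic on a neighbourhood of $\Delta$ and which, {\em as maps to $X \subset \C^N$}, are limits of elements of $S_d$.

\begin{prop} \label{th:frontier}
$\partial S_d$ is contained in countably many jet submanifolds of weight at least $a(d)+1$.
\end{prop}

\proof By second countability it suffices to treat those discs which lie close, in $\Hol(\Delta,\C^N)$, to a given $u_0 \in \partial S_d$.

{\em A finite-dimensional model.} The polynomial vector fields on $\C^N$ which are tangent to $X$ span $TW$. After multiplying them by a high power of the maximal ideal of $x$, we may assume that they lift to vector fields on $Y$ which vanish along $E$. Generic linear combinations $v_1,\dots,v_n$ of such fields are independent along the real curve $u_0(\partial\Delta)$, because dependence is a condition of real codimension two. For the same reason, a generic linear map $\pi: \C^N \rightarrow \C^n$ is a local isomorphism on $X$ along this curve.

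For small $\zeta \in \C^n$, let $\Theta(\zeta,\cdot)$ be the time one flow of $\sum_i \zeta_iv_i$. Applying it pointwise, we let small maps $\zeta \in \Hol(\Delta,\C^n)$ act on discs. This preserves the set of discs in $X$, and does not change the divisors $u^*E_j$.

The operator $\zeta \mapsto \pi(\sum_i \zeta_i v_i(u_0))$ on $\Hol(\Delta,\C^n)$ is multiplication by a holomorphic matrix which is invertible on $\partial\Delta$. It is injective, and its image has a finite-dimensional complement $F$ consisting of polynomials. By the implicit function theorem, for $u \in \Hol(\Delta,\C^N)$ close to $u_0$ there are unique small $\zeta(u)$ and $t(u) \in F$, depending holomorphically on $u$, such that
\[
\pi\,\Theta(-\zeta(u),u) = \pi u_0 + t(u).
\]
For small $t \in F$ there is a unique map $u_t$ from a thin collar of $\partial\Delta$ to $X$ which is close to $u_0$ and satisfies $\pi u_t = \pi u_0 + t$. It extends holomorphically over $\Delta$ iff its negative Laurent coefficients vanish. This defines an analytic subset $Z$ of a small ball in $F$. We conclude that
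\begin{equation} \label{eq:model}
(t,\zeta) \longmapsto \Theta(\zeta,u_t)
\end{equation}
identifies a neighbourhood of $0$ in $Z \times \Hol(\Delta,\C^n)$ homeomorphically with a neighbourhood of $u_0$ among discs in $X$. Under this identification, $S_d$ corresponds to the product of $Z_d = \{t \in Z : u_t \in S_d\}$ with the second factor.

{\em Weights.} The sets $\{t \in Z : \beta(u_t) \geq l\}$ are analytic. To see this, take a linear combination $f$ of the $f_i$ which has no zeros on $u_0(\partial\Delta)$. By Weierstrass division, the algebras $\Hol(\Delta,\C)/(f \circ u_t)$ form a holomorphic vector bundle. The number $\beta(u_t)$ is the codimension of the ideal generated in them by the $f_i \circ u_t$.

Hence any analytic subset of $Z$ is a countable union of connected complex manifolds $T$ on which $\beta$ is constant. Along such a $T$ the lifts of the $u_t$ vary continuously by Lemma \ref{th:lifts}, and therefore holomorphically. Restricting \eqref{eq:model} to $t \in T$ gives a submanifold $Q_T \subset \HH(\Delta)$, since $u \mapsto (t(u),\zeta(u))$ is a holomorphic left inverse. Varying $\zeta$ produces all holomorphic combinations of $n$ sections of $u^*TY$ which are independent on $\partial\Delta$. These include all sections divisible by their determinant. So $Q_T$ is a jet submanifold.

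To find its weight, consider the map $u \mapsto \pi u$. Let $e_\pi$ be the frame along $u(\partial\Delta)$ which $\pi$ takes to the standard basis. The number $\mu_0 = \mu(e_\pi)$ is the same for all the discs in question. By Lemma \ref{th:discrepancy}, the Jacobian of $\pi: Y \rightarrow \C^n$ has $\kappa(u)-\mu_0$ zeros along $u$. So on $\HH(\Delta)$ our map is Fredholm of complex index $\mu_0-\kappa(u)$. On $Q_T$ it has index $\dim T - \dim F$, because its derivative in $\zeta$ has index $-\dim F$. The difference of the two indices is the codimension of $Q_T$. Therefore
\begin{equation} \label{eq:weight}
w(Q_T) = \mu_0 + \dim F - \dim T.
\end{equation}

{\em The closure of $Z_d$.} Let $Z' \subset Z$ be the analytic set where all the $f_i \circ u_t$ vanish to order at least $b(d)$ at the centre. Let $Z'' \subset Z'$ be the analytic set where $\beta > b(d)$. By Lemma \ref{th:lifts}, the numbers $u_t \cdot E_j$ are locally constant on $Z' \setminus Z''$. So $Z_d$ is open and closed in $Z' \setminus Z''$. Its closure $\bar{Z}_d$ is thus a union of irreducible components of $Z'$, none of which lies in $Z''$. It follows that $\bar{Z}_d \setminus Z_d = \bar{Z}_d \cap Z''$ is analytic, of dimension less than $\dim \bar{Z}_d$.

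Take a manifold $T_0 \subset Z_d$ of dimension $\dim\bar{Z}_d$. Since $Q_{T_0} \subset S_d$, we have $w(Q_{T_0}) \geq a(d)$. Near $u_0$, the set $\partial S_d$ is covered by countably many $Q_T$ with $T \subset \bar{Z}_d \setminus Z_d$. By \eqref{eq:weight} these have weight at least $a(d)+1$. \qed

We return to the setting of section \ref{subsec:discs}. A point $z \neq 0$ with $u(z) = x$ is called an {\em avoidable passage} of $u$ if, near $z$, the map $u$ is a uniform limit of $I$-holomorphic maps which miss $x$.

\begin{cor} \label{th:generic}
Fix $J$ and an end $J'$ as in Lemma \ref{th:end-index}. For generic $h \in H$, consider the $J$-discs $u$ with end $J'$ and $\Psi(u) = h$, all of whose passages at $z \neq 0$ are avoidable. They satisfy $a_0(u) \leq a$, and equality holds for at most countably many of them.
\end{cor}

\proof Surround the passages by small disjoint discs $\Delta_1,\dots,\Delta_l$, with rational centres and radii, such that $J = I$ near the graph of $u|\Delta_i$. By Proposition \ref{th:frontier} with $d = 0$, each $u|\Delta_i$ lies in one of countably many jet submanifolds $Q_i$ of weight at least one. Since jets can be prescribed, the restriction map from the manifold of Lemma \ref{th:end-index} is transverse to $\prod_i Q_i$. On the preimage, $\Psi$ has index
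\[
2\big(a-a_0(u)-\textstyle\sum_i w(Q_i)\big) \leq 2(a-a_0(u)-l).
\]
There are countably many such manifolds, and we apply the Sard--Smale theorem \cite{smale} to each. \qed

\begin{cor} \label{th:closed}
Let $(J^\tau)_{0 \leq \tau \leq 1}$ be a path of admissible families, and let $h \in H$ be generic. Suppose that $\tau_k \rightarrow \tau$, and that $u_k \in \NN(J^{\tau_k})$ converge uniformly, as maps to $U$, to some $u \in \MM(J^\tau)$ with $\Psi(u) = h$. Then $u \in \NN(J^\tau)$.
\end{cor}

\proof All passages of $u$ at $z \neq 0$ are avoidable. On a small disc $\Delta_0$ centred at the origin, $u$ lies in $S_d \cup \partial S_d$. If $u \notin \NN(J^\tau)$, then either $u|\Delta_0 \in \partial S_d$ or there is a further passage. In both cases Proposition \ref{th:frontier} provides jet submanifolds of total weight at least $a+1$. We argue as in the previous proof, using Lemma \ref{th:fredholm} with a parameter. This places $(\tau,u)$ in one of countably many manifolds on which $\Psi$ has index at most $-1$. A generic $h$ is not in the image of any of them. \qed

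\subsection{Compactness}

For admissible $J$ and $u \in \MM(J)$, Cauchy's estimates bound the derivative of $u$ on the circle $|z| = 3/4$. Stokes' theorem then gives
\begin{equation} \label{eq:area}
\textstyle\int_{D_{3/4}} u^*\omega \leq \EE,
\end{equation}
where the constant $\EE$ is independent of $J$.

\begin{lemma} \label{th:compactness}
Let $J^k$ be admissible families which converge in $C^\infty_{loc}(D \times W)$ to $J$. Assume that each $J_z$ agrees near $x$ with the almost complex structure of some end. Then any sequence $u_k \in \MM(J^k)$ has a subsequence which converges, as maps to $U$, locally uniformly on the open disc. The convergence is smooth wherever the limit is not $x$. If $\Psi(u_k)$ converges in $H$, the subsequence also converges in $W^{2,2}$ on $A$.
\end{lemma}

\proof In the interior of $A$ we can use Montel's theorem. So consider a point $z_0$ with $|z_0|<3/4$. We will prove equicontinuity there, measuring distances in $\C^N$. Let $\psi$ be the function of the end which belongs to $J_{z_0}$. Given $\epsilon>0$, take a nondecreasing function $\chi$ of $\psi$ which vanishes near $x$, and which equals $1$ outside a small neighbourhood of $x$ contained in $U_\epsilon$. Its support $K \subset W$ is compact.

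The form $d\chi \wedge \lambda$ is a nonnegative multiple of $d\psi \wedge d^c\psi$, hence is nonnegative on $J_{z_0}$-complex lines. On $K$ we have $J^k_z \rightarrow J_{z_0}$ uniformly as $k \rightarrow \infty$ and $z \rightarrow z_0$. For small discs $\Delta$ around $z_0$ and large $k$, it follows that
\[
\textstyle\int_\Delta u_k^*(\chi\omega) \leq \int_{\partial\Delta} u_k^*(\chi\lambda) + o(1)\,\EE.
\]
By \eqref{eq:area} and the length-area inequality, one can choose the radius of $\Delta$ in $[\delta,\delta^{1/2}]$ so that the part of $u_k(\partial\Delta)$ in $K$ has length $O(|\log\delta|^{-1/2})$. Take $\delta$ small and $k$ large. Then $u_k(\partial\Delta)$ has diameter at most $3\epsilon$, and the area of $u_k(\Delta)$ outside $U_\epsilon$ is as small as we like. The monotonicity lemma, applied to the graph of $u_k$, shows that $u_k(\Delta)$ stays within distance $\epsilon$ of $U_\epsilon \cup u_k(\partial\Delta)$. Being connected, it has diameter at most $9\epsilon$.

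This gives a locally uniform limit, and elliptic regularity improves the convergence away from $x$. Finally, $q(u_k)-\Psi(u_k)$ extends holomorphically to $|z|>1/2$ and vanishes at $\infty$. If $\Psi(u_k)$ converges, these functions are uniformly bounded, so they converge smoothly near $\partial D$. \qed

If $J = I$ near $(z,x)$, then the limit is $I$-holomorphic near a passage at $z$. This follows from Rad{\'o}'s theorem, applied to the coordinates of $\C^N$.

\subsection{A thin horn}

Fix an end $(J',\psi)$ and constants $c_0$ and $M>0$, and set $\ell(z) = c_0+M\log|z|$. We will use families which equal $J'$ near $(0,x)$, except in the horn $\{\psi \leq \ell(z)\}$. Inside the horn they change back to $I$. The next Lemma says that if the horn is thin enough, a disc approaching $(0,x)$ eventually stays outside it.

\begin{lemma} \label{th:horn}
Let $\Omega \subset D$ be a compact domain with smooth boundary which contains $0$ in its interior, and let $c$ be a number with $\ell<c$ on $\Omega$. Let $J$ be a family which equals $I$ near each point of $(\Omega \setminus \{0\}) \times \{x\}$, and equals $J'$ where $z \in \Omega$ and $\ell(z) \leq \psi \leq c$. Let $u: \Omega \rightarrow U$ be continuous, and $J$-holomorphic away from $0$. Assume that $u(0) = x$, that $\psi \circ u \leq c$ with equality on $\partial\Omega$, and that
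\[
e^{-c}\textstyle\int_{\partial\Omega} u^*\lambda < 2\pi M.
\]
Then $\psi \circ u > \ell$ on a punctured neighbourhood of $0$. For a contact end, the puncture has finite Hofer energy, and the period of its asymptotic orbit is less than $2\pi M$.
\end{lemma}

\proof The function $\phi = \max(\psi \circ u,\ell)$ is subharmonic. Indeed, $u$ is $J'$-holomorphic where $\psi \circ u>\ell$, and at the remaining points $z \neq 0$ the mean value inequality follows from that for $\ell$. Since $\phi$ is bounded above, the origin is removable. Let $\nu = dd^c\phi/2\pi$. Along $\partial\Omega$ we have $d^c\phi = e^{-c}u^*\lambda$. Hence the total mass $m_0$ of $\nu$ is less than $M$.

Near $0$, Riesz's representation gives
\[
\phi(z) \geq \textstyle\int \log\big||z|-|z'|\big|\, d\nu(z') - \mathrm{const}.
\]
For any $z'$, the average of $\log\big|s-|z'|\big|$ over $s \in [t/2,t]$ is at least $\log(t/4)-1$. So there are a constant $C$ and, for all large $i$, radii $s_i \in [4^{-i}/2,4^{-i}]$ such that $\phi \geq m_0\log s_i - C$ on the circle $|z| = s_i$.

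Let $R_i$ be the annulus $s_{i+1} \leq |z| \leq s_i$. Choose $c_i$ less than $m_0\log s_{i+1}-C$, and within distance one of it, such that $c_i$ and $c_i-2$ are regular values of $\psi \circ u$. Since $M>m_0$, we have $\ell<c_i-2$ on $R_i$ for large $i$. In particular $\psi \circ u>c_i$ on $\partial R_i$.

Suppose that $\psi \circ u \leq \ell$ at some point of $R_i$. The component $\Omega_i$ of $\{\psi \circ u \leq c_i\}$ containing that point lies in the interior of $R_i$. Its part between the levels $c_i-2$ and $c_i$ is $J'$-holomorphic, and crosses the level $c_i-1$. By Stokes' theorem and \eqref{eq:monotone},
\[
2\pi\,\nu(\Omega_i) = e^{-c_i}\textstyle\int_{\partial\Omega_i} u^*\lambda = e^{-c_i}\int_{\Omega_i} u^*\omega \geq \hbar.
\]
As $\nu$ is finite, this can happen for only finitely many $i$. That proves the first statement.

For a contact end we now have $d^c\phi = u^*\alpha$ near the puncture. The integral of $u^*d\alpha$ there is at most $2\pi m_0$, and so is that of $u^*\alpha$ over any sufficiently low regular level of $\psi \circ u$. This bounds the energy. The period is $2\pi\nu(\{0\})$. \qed

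\section{Contact invariance}

\subsection{The basic result}

\begin{prop} \label{th:basic}
Let $\gamma$ be an arc on $X$, and $(J',\psi)$ an end.
\begin{itemize}
\item[(a)] If the end comes from a singularity $X'$, there is an arc $\gamma'$ on $X'$ with $[\gamma'] = [\gamma]$ and $a(\gamma') \leq a(\gamma)$.
\item[(b)] If it comes from a contact form $\alpha$, there is a closed Reeb orbit $y$ with $[y] = [\gamma]$ and $\CZ(y)+n-1 \leq 2a(\gamma)$. Its period is bounded uniformly for all nondegenerate $\alpha$ in a $C^0$-neighbourhood of any given contact form.
\end{itemize}
\end{prop}

\proof Set $g = [\gamma]$. Only finitely many contact vectors have order at most $b(\gamma)$. Among the arcs in the class $g$ with such a contact vector, take one of least log discrepancy, and replace $\gamma$ by the corresponding model arc. With the notation of section \ref{subsec:discs}, we have then arranged that
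\begin{equation} \label{eq:minimal}
\text{any arc in the class $g$ of order $\leq b$ has log discrepancy $\geq a$.}
\end{equation}

{\em Step 1: an isolating neighbourhood.} Take a generic $h \in H$ with $\sup|h|<\epsilon_0/2$, and define the {\em size} of a disc to be $\sup_A|q(u)-h|$. Let $\mathcal{K}$ be the set of all $u \in \MM(I)$ with $\Psi(u) = h$ and $u(0) = x$, whose germ at $0$ lies in the class $g$ and whose other passages are avoidable. By Lemma \ref{th:unique} and \eqref{eq:minimal}, these discs have $a_0(u) \geq a$. Corollary \ref{th:generic}, for the end defined by $X$ itself, shows that $\mathcal{K}$ is countable. Choose $\sigma \in (0,\epsilon_0/2)$ which is not the size of any element of $\mathcal{K}$.

We claim that there is an $r \in (0,1/4)$ with the following property: {\em if $J$ is admissible and supported in $D_r \times U_r$, then no $u \in \NN(J)$ with $\|\Psi(u)-h\| \leq r$ has size $\sigma$.} Otherwise, take counterexamples $u_k$ with $r_k \rightarrow 0$. By Lemma \ref{th:compactness}, a subsequence converges to some $u \in \MM(I)$ of size $\sigma$, with $u(0) = x$ and $\Psi(u) = h$. Near any $z \neq 0$, the $u_k$ are eventually $I$-holomorphic and miss $x$. So the other passages of $u$ are avoidable. On a small circle around $0$, the map $u$ is homotopic in $W$ to $u_k$, and hence to $u_k|\partial D$, which represents $g$. Thus $u \in \mathcal{K}$, a contradiction.

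{\em Step 2: a barrier.} There is an $\eta \in (0,r)$ with the following property: {\em if $J$ is admissible and supported in $D_r \times U_\eta$, then any $u \in \MM(J)$ satisfies $|u| \geq 2\eta$ on some circle $|z| = t$ with $r/4 \leq t \leq r/2$.} Indeed, counterexamples with $\eta_k \rightarrow 0$ would have a subsequence converging to an $I$-holomorphic disc. That disc is not identically $x$, so it misses $x$ on one of these circles. This is a contradiction for large $k$.

{\em Step 3: the almost complex structures.} Choose $c_0$ so that the end is defined on $\{\psi \leq c_0+1\}$, and so that this set lies in $U_\eta$. Choose $M>1$ with
\begin{equation} \label{eq:thin}
2\pi M > e^{1-c_0}\EE,
\end{equation}
and set $\ell(z) = c_0+M\log|z|$. On $\{\psi \leq c_0+1\}$, take a smooth path $(I_s)_{0 \leq s \leq 1}$ of compatible almost complex structures from $I$ to $J'$. Let $\chi: \R \rightarrow [0,1]$ be a smooth function which vanishes near $(-\infty,-1]$ and equals $1$ on $[0,\infty)$. The product
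\[
s(z,p) = \chi(1-2|z|/r)\;\chi(c_0-\psi(p))\;\chi(\psi(p)-\ell(z))
\]
extends to a smooth function on $D \times W$. Define $J^\infty = I_s$, and for $k \geq 1$ and $0 \leq \tau \leq 1$ define $J^{k,\tau} = I_{\tau s\chi(\psi+k)}$.

All these families are supported in $D_r \times U_\eta$, and equal $I$ where $\psi \leq \ell(z)-1$. For each $k$, $(J^{k,\tau})$ is a path of admissible families which starts at $I$. The endpoints $J^{k,1}$ converge to $J^\infty$ in $C^\infty_{loc}(D \times W)$. Finally, $J^\infty = J'$ where $|z| \leq r/2$ and $\ell(z) \leq \psi \leq c_0$. Near $x$, the structure $J^\infty_z$ therefore agrees with $I$ for $z \neq 0$, and with $J'$ for $z = 0$.

Now choose $h' \in H$ with $\|h'-h\|<r$ and $\sup|h'-h|<\sigma$. We require it to be generic in the sense of Corollary \ref{th:generic} for $(J^\infty,J')$, and in the sense of Corollary \ref{th:closed} for each path $(J^{k,\tau})$. We also require it to be a regular value of $\Psi$ on each $\bigcup_\tau \{\tau\} \times \NN(J^{k,\tau})$ and on its boundary. These are countably many conditions.

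{\em Step 4: existence of discs.} For fixed $k$, consider the pairs $(\tau,u)$ such that $u \in \NN(J^{k,\tau})$ has size less than $\sigma$ and $\Psi(u) = h'$. They form a one-manifold whose boundary lies over $\tau = 0,1$. We claim that it is compact. By Lemma \ref{th:compactness}, any sequence has a subsequence which converges as maps to $U$. The limit lies in $\NN(J^{k,\tau})$ by Corollary \ref{th:closed}, and has size less than $\sigma$ by Step 1. By Lemma \ref{th:lifts}, applied near $z = 0$, the convergence also holds in $Y$.

By Lemma \ref{th:unique}, the only boundary point over $\tau = 0$ is $\gamma_{h'}$. A compact one-manifold has an even number of boundary points. Hence there is a $u_k \in \NN(J^{k,1})$ of size less than $\sigma$ with $\Psi(u_k) = h'$.

{\em Step 5: the limit.} By Lemma \ref{th:compactness}, a subsequence of the $u_k$ converges to a continuous map $u$ near $\gamma$, with $u(0) = x$ and $\Psi(u) = h'$, which is $J^\infty$-holomorphic away from $0$. Near any point $(z,x)$ with $z \neq 0$, all our families equal $I$. So the passages of $u$ in the connected set $D \setminus \{0\}$ are isolated and avoidable.

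The conclusion of Step 2 passes to the limit $u$. Take a regular value $c \in (c_0-1,c_0)$ of $\psi \circ u$. The component $\Omega$ of $\{\psi \circ u \leq c\}$ which contains $0$ then lies in $D_{r/2}$, where $\ell<c_0-1$. By \eqref{eq:area},
\[
\textstyle\int_{\partial\Omega} u^*\lambda = \lim_k \int_{\partial\Omega} u_k^*\lambda = \lim_k \int_\Omega u_k^*\omega \leq \EE.
\]
In view of \eqref{eq:thin}, Lemma \ref{th:horn} applies. It shows that $u$ is a $J^\infty$-disc with end $J'$. Corollary \ref{th:generic} now gives $a_0(u) \leq a$. As in Step 1, a small circle around $0$ is mapped to a loop in the class $g$. This provides the required arc or orbit. The period of the orbit is less than $2\pi M$. Since $r$, $\eta$ and $\EE$ do not depend on the end, $c_0$ and $M$ can be kept fixed under $C^0$-small changes of $\alpha$. \qed

\subsection{Minimal log discrepancies}

\begin{theorem} \label{th:invariance}
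Let $X$ and $X'$ be normal isolated singularities of dimension $n \geq 2$, whose links are contactomorphic and have torsion first Chern class. Then
\[
\mld(X) = \mld(X').
\]
In particular, $X$ is log canonical iff $X'$ is. If the contactomorphism $\Phi$ preserves coorientations, then $\age_X(g) = \age_{X'}(\Phi_*g)$ for every free homotopy class $g$.
\end{theorem}

\proof Suppose that $\Phi$ preserves coorientations. Proposition \ref{th:basic}(a) gives $\age_{X'}(\Phi_*g) \leq \age_X(g)$. Exchanging $X$ and $X'$ gives the reverse inequality. By \eqref{eq:mld}, the minimal log discrepancies agree. If $\Phi$ reverses coorientations, replace $X'$ by its complex conjugate. This reverses the coorientation of the link, and leaves the discrepancies unchanged. \qed

For a closed Reeb orbit $y$ of a possibly degenerate contact form, let $P_y$ be the linearized return map on $\xi$. McLean's invariants are
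\[
\lSFT(y) = \CZ(y) - {\textstyle\frac12}\dim\ker(P_y-\mathrm{id}) + n-3, \qquad \hmi(L,\xi) = \sup_\alpha\,\inf_y\, \lSFT(y).
\]
Here $\CZ$ is the Robbin--Salamon extension of the Conley--Zehnder index, and $\alpha$ runs over all contact forms with the given coorientation. For $H^1(L;\Q) = 0$ the indices do not depend on the grading. Under that assumption, McLean proves by constructing suitable contact forms \cite[Section 5]{mclean} that
\begin{equation} \label{eq:mclean}
\hmi(L,\xi) \geq 2\,\mld(X)-2.
\end{equation}
This part of his paper does not require $X$ to be canonical. (His minimal discrepancy is $\mld(X)-1$.)

\begin{theorem} \label{th:reeb}
Let $X$ be a normal isolated singularity of dimension $n \geq 2$ with $c_1(\xi)$ torsion. For every arc $\gamma$ and every contact form on $(L,\xi)$ with the given coorientation, there is a closed Reeb orbit $y$ such that $[y] = [\gamma]$ and $\lSFT(y) \leq 2a(\gamma)-2$. If $H^1(L;\Q) = 0$, then
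\[
\hmi(L,\xi) = 2\,\mld(X)-2.
\]
\end{theorem}

\proof Approximate the contact form in $C^\infty$ by nondegenerate ones. Proposition \ref{th:basic}(b) gives orbits $y_i$ in the class $[\gamma]$, of bounded period, with $\CZ(y_i)+n-3 \leq 2a(\gamma)-2$. A subsequence converges to a closed orbit $y$ of the given form. A small perturbation changes the index by at most half the nullity, so that $\CZ(y_i) \geq \CZ(y)-\frac12\dim\ker(P_y-\mathrm{id})$ for large $i$. This proves the first statement. Together with \eqref{eq:mld} it gives $\hmi(L,\xi) \leq 2\,\mld(X)-2$, and \eqref{eq:mclean} is the opposite inequality. \qed

\begin{examples}
(a) The hypersurface $p_0^k+\dots+p_n^k = 0$ is resolved by one blowup, and the exceptional divisor has log discrepancy $n+1-k$. Any normal isolated singularity with the same contact link therefore has minimal log discrepancy $0$ if $k = n+1$, and is not log canonical if $k>n+1$. In the second case, every contact form on the link has closed Reeb orbits of arbitrarily negative index.

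(b) A normal isolated Gorenstein singularity is log canonical iff it is Du Bois \cite{ishii}. Among such singularities, and in particular among isolated complete intersections of dimension at least two, the Du Bois property is thus determined by the contact link.
\end{examples}

\end{document}
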